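\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\gr}{\operatorname{grad}}
\newcommand{\app}{\mathrm{app}}
\newcommand{\cX}{\mathcal X}
\newcommand{\sM}{\mathsf M}
\newcommand{\sJ}{\mathsf J}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Instabilities of relativistic stars\\ at and beyond the maximal mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a static, spherically symmetric gaseous star in general relativity. We prove that it is nonlinearly unstable for the free boundary Einstein--Euler system whenever it has a growing radial mode, and also at every nondegenerate extremum of the mass curve, even if no mode grows. Suitable perturbations of size $\varepsilon$ reach a fixed size in times of order $\log(1/\varepsilon)$ when there is a growing mode, and $\varepsilon^{-1/2}$ otherwise.
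\end{abstract}

\section{Introduction}

Consider a spherically symmetric ball of perfect fluid, surrounded by vacuum and moving under its own gravity according to Einstein's equations. The gravitational constant and the speed of light are set to one. The pressure $P$ is a function of the energy density $\rho$, on which we make two assumptions:
\begin{itemize}
\item {\bf A1.} $P$ is smooth on $(0,\infty)$, and $c^2:=dP/d\rho>0$.
\item {\bf A2.} For some $\gamma>1$, the function $\rho^{-\gamma}P$ has a positive limit as $\rho\to0$, and $(\rho\partial_\rho)^i(\rho^{-\gamma}P)\to0$ for every $i\ge1$.
\end{itemize}
They hold for all polytropes and for the ideal neutron gas of Oppenheimer and Volkoff \cite{OV}. The specific enthalpy $h$ and the baryon density $n$ are given by
$$
h=\exp\int_0^P\frac{dP}{\rho+P},\qquad n=\frac{\rho+P}{h},\qquad\text{so that}\quad dP=n\,dh,\quad d\rho=h\,dn .
$$

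Label the fluid shells by $r\in[0,r_*]$, and write $'=\partial_r$. In comoving coordinates the metric is $-h^{-2}dt^2+(R'/\Gamma)^2dr^2+R^2d\Omega^2$, and the Einstein--Euler system takes the form found by Misner and Sharp \cite{MS}:
\begin{equation}\label{EE}
\begin{gathered}
hR_t=V,\qquad hm_t=-4\pi R^2PV,\qquad hV_t=-\frac{\Gamma^2P'}{nhR'}-\frac m{R^2}-4\pi RP,\\
R^2nR'=a(r)\Gamma,\qquad m'=4\pi R^2\rho R',\qquad \Gamma^2=1+V^2-\frac{2m}R .
\end{gathered}
\end{equation}
Here $R$ is the area radius, $V$ is its derivative with respect to the proper time of the fluid, $m$ is the enclosed mass, and $4\pi a(r)\,dr$ is the conserved baryon number of a shell. One requires $R=m=0$ at the centre and $P=0$ at the free surface $r=r_*$. The exterior is the Schwarzschild spacetime of mass $m(t,r_*)$.

A \emph{static star} is a solution with $V=0$ and $R=r$, that is, a solution of the Tolman--Oppenheimer--Volkoff (TOV) equations
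\begin{equation}\label{TOV}
m_0'=4\pi r^2\rho_0,\qquad -\frac{h_0'}{h_0}=\psi:=\frac{m_0+4\pi r^3P_0}{r^2\Gamma_0^2},\qquad \Gamma_0^2=1-\frac{2m_0}r ,
\end{equation}
such that:
\begin{itemize}
\item it is regular at the centre, with central pressure $p=P_0(0)>0$;
\item it has a finite radius $r_*$, with $P_0>0$ on $[0,r_*)$ and $P_0(r_*)=0$;
\item $\Gamma_0>0$ on $[0,r_*]$.
\end{itemize}
In the interior it is a smooth function of $r^2$ and $p$; see \cite{RS} for the construction. Its mass is $M(p)=m_0(r_*)$. We shall see that nearby central pressures also give static stars and that $M$ is smooth. From now on a static star is fixed and $a=r^2n_0/\Gamma_0$. With $d=r_*-r$ and $\alpha=1/(\gamma-1)$, we have
\begin{equation}\label{vac}
h_0-1\asymp c_0^2\asymp d,\qquad n_0\asymp d^{\alpha},\qquad P_0\asymp d^{\alpha+1}.
\end{equation}
This is the physical vacuum boundary, at which \eqref{EE} ceases to be strictly hyperbolic.

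The linear theory goes back to Chandrasekhar \cite{Ch}. The energy of a radial displacement $rX/h_0$ is
\begin{equation}\label{q}
q(X)=\int_0^{r_*}\frac{n_0}{\Gamma_0h_0^2}\Big[\frac{c_0^2}{r^2}\big((r^3X)'\big)^2-\Big(\frac{4\psi}r+\psi^2-\frac{8\pi P_0}{\Gamma_0^2}\Big)r^4X^2\Big]dr .
\end{equation}

\begin{definition}\label{def}
Let $\Lambda$ be the infimum of $q(X)$ over all $X$ with $\int_0^{r_*}r^4n_0\Gamma_0^{-3}X^2dr=1$. The star has a growing mode if $\Lambda<0$. In that case we set $\lambda=\sqrt{-\Lambda}$.
\end{definition}

According to the turning point principle of Zel'dovich and Wheeler, stability is lost at the maximum of the mass curve; see \cite{HTWW}. At the linear level this is now a theorem. For a class of equations of state that are asymptotically linear at high density, Had\v zi\'c, Lin and Rein \cite{HLR} proved that all stars of large central redshift have a growing mode. Had\v zi\'c and Lin \cite{HL} then counted these modes from the mass--radius curve. Hao and Xu \cite{HX} recently treated the linear problem for liquid stars, whose density is positive at the surface.

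Nonlinear results are mostly Newtonian. Jang \cite{Jang} proved the instability of Lane--Emden stars for $6/5<\gamma<4/3$. Lin and Wu \cite{LW} obtained conditional results for general pressure laws, at equilibria that have a growing mode and are not extrema of the mass. In general relativity, Hao and Miao \cite{HM} proved nonlinear instability at large central density for the hard phase model, a liquid whose sound speed is the speed of light. For gaseous stars, Makino \cite{Mak} constructed solutions that follow a linear oscillation on a prescribed finite time interval, under an arithmetic restriction on $\gamma$. As far as we know, nonlinear instability was open for all relativistic gaseous stars, and no result covered the star of maximal mass, at which the linear theory predicts no exponential growth.

We settle both questions. Perturbations are measured by $u=(v,z,Y)$, $Y=(\xi,\zeta)$, where
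\begin{equation}\label{u}
R^2V=r^3v,\qquad P=P_0(1+z),\qquad R=r(1+\xi),\qquad m=m_0+r^3\zeta ,
\end{equation}
and we put $\|u(t)\|_{(j)}=\sum_{i\le j}\|\partial_t^iu(t)\|_{L^\infty}$. Note that $z$ is the \emph{relative} change of pressure, up to the surface. By a solution of class $C^j$ we mean the following. The norm $\|u(t)\|_{(j)}$ is bounded and $|u|\le1/2$. The function $u$ and the metric are $C^j$ in $(t,x)$ for $r=|x|<r_*$, centre included. Finally, $R,V,m,h$ are Lipschitz up to the surface, where the metric matches the Schwarzschild exterior with continuous first and second fundamental forms.

\begin{theorem}\label{main}
Assume {\bf A1} and {\bf A2}. Suppose that the static star satisfies
$$
\Lambda<0\quad\text{(which holds if $M'(p)<0$)},\qquad\text{or}\qquad M'(p)=0\ne M''(p).
$$
Set $\theta(t)=e^{\lambda t}$ if $\Lambda<0$, and $\theta(t)=t^{-2}$ otherwise. For every $j\ge2$, the system \eqref{EE} has a solution of class $C^j$ on some interval $(-\infty,t_0]$, with the same mass and baryon distribution as the star, such that as $t\to-\infty$
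\begin{equation}\label{asy}
\begin{gathered}
\|u(t)\|_{(j)}=O(\theta),\qquad R(t,r_*)-r_*=b\,\theta\,(1+O(\theta)),\\ V(t,r_*)=b\,\dot\theta\,(1+O(\theta)),
\end{gathered}
\end{equation}
with $b\ne0$. If $\Lambda<0$, both signs of $b$ occur. Otherwise $b$ has the sign of $M''(p)$.

Consequently, there is $\delta>0$ such that for every small $\varepsilon>0$ some solution of class $C^j$ on an interval $[0,T_\varepsilon]$ satisfies
$$
\|u(0)\|_{(j)}\le\varepsilon,\qquad |R(T_\varepsilon,r_*)-r_*|\ge\delta,\qquad |V(T_\varepsilon,r_*)|\ge\delta .
$$
Here $T_\varepsilon=\lambda^{-1}\log(1/\varepsilon)+O(1)$ if $\Lambda<0$, and $T_\varepsilon=O(\varepsilon^{-1/2})$ otherwise.
\end{theorem}

The scalar $V$ vanishes on every static star. The instability is therefore neither a coordinate effect nor a drift along the family of equilibria. At a nondegenerate maximum of the mass with no growing mode, our solution describes a star that starts to contract.

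The method comes from the work of Han-Kwan and Nguyen \cite{HKN} on the mean field limit. They had at their disposal a stability estimate whose rate could not be compared with the unstable eigenvalue. They made that rate harmless by running Grenier's scheme \cite{G} to an order chosen in terms of it. We do the same, and observe that the device does not need exponential growth. At a turning point, the amplitude of the neutral mode formally solves $\ddot x=\mathrm{const}\cdot x^2$, which has a solution proportional to $t^{-2}$. Along this solution the linearized operator is modified by terms of order $t^{-2}$. Such terms are critical: the energy method allows errors to grow like $|t|^{C}$, and gives no useful value for $C$. An approximate solution whose error is $O(t^{-2K})$, with $K$ large, overcomes this growth.

Other ingredients have known antecedents. Exact solutions were built from high order expansions at infinite time by Duyckaerts and Merle \cite{DM}. Instability at a degenerate turning point was proved for standing waves by Comech and Pelinovsky \cite{CP}. The use of time derivatives and Hardy type inequalities at a physical vacuum follows Coutand and Shkoller \cite{CS}. Here only time derivatives are commuted with the equations. This is why every $\gamma>1$ is allowed, although the background is in general not smooth at the surface.

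\begin{remark}
The theorem applies to all the linearly unstable stars of \cite{HLR,HL} whose equation of state satisfies {\bf A1} and {\bf A2}, and its proof does not use those works. It does not describe the evolution after $T_\varepsilon$; in particular, we do not prove that a black hole forms. Points with $\Lambda=M'=M''=0$ are not covered.
\end{remark}

Sections \ref{sec2} to \ref{sec4} contain the proof. The weighted estimates it relies on are in the appendix.

\section{Spectral analysis}\label{sec2}

We first put \eqref{EE} in symmetric form. With $Q=R^2V$ and $\Gamma^2=1+V^2-2m/R$, consider the evolution equations
\begin{gather}
\Big(\frac{R^3}3\Big)_t=\frac Qh,\qquad m_t=-\frac{4\pi PQ}h,\qquad \frac{a\Gamma h}{n^2}\,n_t+Q'=0,\label{ev1}\\
\frac{ah^2}{R^2\Gamma}V_t+P'+\frac{ah}{R^2\Gamma}\Big(\frac m{R^2}+4\pi RP\Big)=0 .\label{ev2}
\end{gather}
They imply \eqref{EE} as soon as the constraints
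\begin{equation}\label{con}
\mathcal C_1:=\Big(\frac{R^3}3\Big)'-\frac{a\Gamma}n=0,\qquad \mathcal C_2:=m'-\frac{4\pi a\Gamma\rho}n=0
\end{equation}
hold. These are conserved. Indeed, \eqref{ev1}--\eqref{ev2} give $a\Gamma_t=-QP'/h^2$, and from $dP=n\,dh$ and $d(\rho/n)=P\,dn/n^2$ we get
\begin{equation}\label{prop}
\begin{aligned}
\partial_t\mathcal C_1&=\Big(\frac Qh\Big)'+\frac{QP'}{nh^2}-\frac{Q'}h=0,\\
\frac{\partial_t\mathcal C_2}{4\pi}&=-\Big(\frac{PQ}h\Big)'+\frac{\rho\,QP'}{nh^2}+\frac{PQ'}h=0 .
\end{aligned}
\end{equation}

Set $\mu=m_0/r^3$, $\omega=1/(\Gamma_0h_0^2)$, $\Pi=\omega P_0$, and
$$
\dv v=\frac{(r^3v)'}{r^2},\qquad \gr z=\frac{(\Pi z)'}{rn_0}.
$$
Multiply \eqref{ev2} by $\omega/(rn_0)$. In the variables \eqref{u}, the system \eqref{ev1}--\eqref{ev2} becomes
\begin{equation}\label{sys}
A\,v_t+\gr z=F,\qquad B\,z_t+\dv v=0,\qquad Y_t=G\,v,
\end{equation}
where $A,B,F,G$ are the following functions of $(r,u)$:
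\begin{gather*}
A=\frac{h^2}{h_0^2\Gamma_0^2\Gamma(1+\xi)^4},\qquad B=\frac{n_0P_0\Gamma}{\Gamma_0n^2c^2},\qquad G=\Big(\frac1{h(1+\xi)^2},-\frac{4\pi P}h\Big),\\
F=\omega\big(\varphi(r,0)-\varphi(r,u)\big)+\frac{\omega'P_0}{rn_0}z,\\
\varphi=\frac h{\Gamma_0\Gamma}\Big[\frac{\mu+\zeta}{(1+\xi)^4}+\frac{4\pi P}{1+\xi}-\frac{2v^2}{(1+\xi)^7}\Big],\\
\Gamma^2=1+r^2\Big[\frac{v^2}{(1+\xi)^4}-\frac{2(\mu+\zeta)}{1+\xi}\Big].
\end{gather*}
By \eqref{TOV}, $\omega'/\omega=r(\mu+4\pi\rho_0+8\pi P_0)/\Gamma_0^2$. By {\bf A2}, as $P\to0$ the ratio $P/(nc^2)$ has a positive limit. Moreover, for $i\ge1$, the functions $(P\partial_P)^i\log n$ and $(P\partial_P)^i\log c$ are bounded, and $(P\partial_P)^ih=O(P^{1-1/\gamma})$. Together with \eqref{vac}, this gives the following properties for small $|u|$, uniformly in $r$.
\begin{itemize}
\item[(S1)] $A,B,F,G$ are even in $v$, and they are bounded together with all their $u$-derivatives. $A$ and $B$ are bounded below by a positive constant.
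\item[(S2)] Every $u$-derivative of $A,F,G$ that contains $\partial_z$ is $O(d)$. Every $u$-derivative of $B$ that contains $\partial_v$ or $\partial_Y$ is $O(r)$.
\item[(S3)] $F(r,0)=0$ and $\partial_zF(r,0)=0$.
\end{itemize}
The last identity is the reason for the choice of $\omega$. We write $A_0=\Gamma_0^{-3}$, $B_0$, $G_0$, $F_Y$ for the values of $A,B,G,\partial_YF$ at $u=0$. A direct computation yields
$$
U:=-F_Y\cdot G_0=-\omega\Big(\frac{4\psi}r+\psi^2-\frac{8\pi P_0}{\Gamma_0^2}\Big).
$$

Let $H_1=L^2(r^4n_0\,dr)$ and $H_2=L^2(r^2\Pi\,dr)$, with scalar products $\langle\cdot,\cdot\rangle_1$ and $\langle\cdot,\cdot\rangle_2$. We regard $\dv:H_1\to H_2$ and $\gr:H_2\to H_1$ as operators on their maximal domains. By Lemma \ref{weights}, $\gr=-\dv^*$, and the domain of $\dv$ embeds compactly in $H_1$. The form \eqref{q} is
$$
q(X)=\langle B_0^{-1}\dv X,\dv X\rangle_2+\langle UX,X\rangle_1 .
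$$
Relative to $\langle A_0\cdot,\cdot\rangle_1$ it therefore has discrete spectrum, with lowest eigenvalue $\Lambda$.

For $E\in\mathbb R$ and $f,g\in L^\infty$, consider the problem
\begin{equation}\label{stat}
\gr z+(U-EA_0)X=f,\qquad B_0z+\dv X=g .
\end{equation}
Its weak form is $q(X,\phi)-E\langle A_0X,\phi\rangle_1=\langle f,\phi\rangle_1+\langle B_0^{-1}g,\dv\phi\rangle_2$, to which the Fredholm alternative applies. Repeated use of \eqref{gain} shows that $X,z,\dv X,\gr z$ are bounded for every solution. If $f=g=0$, then \eqref{rep} gives $|z(r)|\le C\sup_{[r,r_*]}|X|$, and so
$$
|X(r)|\le C|X(r_*)|+Cd\sup_{[r,r_*]}|X|\qquad\text{near }r_* .
$$
Hence an eigenfunction cannot vanish at $r_*$, and all eigenvalues are simple. We denote by $e$ an eigenfunction for $\Lambda$, and put $z_e=-B_0^{-1}\dv e$ and $\mathbf e=(0,z_e,G_0e)$. The quadratic terms of \eqref{sys} in this direction are
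$$
f_*=\tfrac12\partial_u^2F(r,0)[\mathbf e,\mathbf e],\qquad g_*=-\tfrac12\big(\partial_uB(r,0)\mathbf e\big)z_e,\qquad \eta_*=\tfrac12\big(\partial_uG(r,0)\mathbf e\big)e,
$$
and we define
\begin{equation}\label{beta}
\beta=\langle f_*+F_Y\cdot\eta_*,e\rangle_1-\langle g_*,z_e\rangle_2 .
\end{equation}

We now relate $\Lambda$ and $\beta$ to the mass curve. The link between $\Lambda$ and $M'$ is classical \cite{HTWW,HL}, but we need the computation to second order.

\medskip\noindent\emph{The neighbouring equilibria.} Take the TOV solution with central pressure $p(1+s)$, and label its shells so that the baryon distribution is $a(r)$. On each interval $[0,r_1]$ with $r_1<r_*$, and for small $s$, this gives a smooth family $(R,m,P)(s,r)$ solving \eqref{ev2} and \eqref{con} with $V=0$. Put $Q=hR^2R_s$ and $D=m_s+4\pi PQ/h$. Differentiating $\Gamma^2=1-2m/R$ and \eqref{con} in $s$, we find
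$$
a\Gamma_s=-\frac{aD}{R\Gamma}-\frac{QP'}{h^2},\qquad D'=4\pi ha\Gamma_s+\frac{4\pi QP'}h=-\frac{4\pi ah}{R\Gamma}D .
$$
As $D=0$ at the centre, $D$ vanishes identically. Then $\partial_s\mathcal C_1=0$ gives the last equation of \eqref{ev1}, with $s$ in place of $t$. Define $X$ by $r^3X_s=Q$ and $X|_{s=0}=0$. With the coefficients evaluated at $v=0$, we have shown that
$$
\gr z=F,\qquad Bz_s+\dv X_s=0,\qquad Y_s=GX_s .
$$
The Taylor coefficients $(\hat X_i,\hat z_i,\hat Y_i)$ of $s^i$ are defined on all of $[0,r_*)$. The first one satisfies
\begin{equation}\label{first}
\gr\hat z_1+U\hat X_1=0,\quad B_0\hat z_1+\dv\hat X_1=0,\quad \hat Y_1=G_0\hat X_1,\quad \hat z_1(0)=1 .
\end{equation}

\medskip\noindent\emph{The total mass.} Near the surface, take $P$ as the independent variable in the TOV equations:
$$
\frac{dR}{dP}=-\frac{R(R-2m)}{(\rho+P)(m+4\pi R^3P)},\qquad \frac{dm}{dP}=4\pi R^2\rho\,\frac{dR}{dP}.
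$$
The first right-hand side is $O(P^{-1/\gamma})$, which is integrable, and the second is bounded. The same holds after applying any number of the operators $\partial_R,\partial_m,P\partial_P$. Thus the solution through a point $(R,m,P)$ close to $(r_*,M,0)$ reaches $P=0$, with a final mass $\Psi(R,m,P)$. Rescaling the interval of integration to $[0,1]$ and differentiating with respect to the parameters, we see that $\Psi-m$ and all its derivatives in $\partial_R,\partial_m,P\partial_P$ are $O(P)$. Since $\Psi$ is constant along solutions,
$$
\kappa(r):=\partial_P\Psi(r,m_0,P_0)\longrightarrow\kappa_*=\frac{4\pi r_*^3(r_*-2M)}M>0\qquad\text{as }r\to r_* .
$$
For fixed $r$ near $r_*$ and small $s$, we have $M(p(1+s))=\Psi((R,m,P)(s,r))$. In particular $M$ is smooth. The second component of $G$ is $O(P_0)$, so the coefficient of $s$ in this identity reads
\begin{equation}\label{M1}
pM'(p)=\kappa P_0\hat z_1+O(P_0|\hat X_1|).
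\end{equation}

Suppose that $\Lambda\ge0$. By \eqref{first}, $\hat X_1(0)=-B_0(0)/3<0$. If $\hat X_1$ vanished at some $r_1\in(0,r_*)$, an integration by parts would give $q(\hat X_1\mathbf 1_{(0,r_1)})=0$. This truncation would minimize $q$, so it would be an eigenfunction vanishing at $r_*$, which is impossible. Hence $\phi=-r^3\hat X_1$ is positive on $(0,r_*)$. By \eqref{first} and \eqref{M1}, near $r_*$,
$$
\phi'=\frac{r^2B_0\,pM'(p)}{\kappa P_0}+O(\phi).
$$
If $M'(p)\le0$, then $\phi$ is bounded by Gronwall's lemma. Since $1/P_0$ is not integrable and $\phi>0$, this excludes $M'(p)<0$. If $M'(p)=0$, then \eqref{M1} shows that $\hat z_1$ is bounded as well. In that case $\Lambda=0$, and we may take $e=\hat X_1$.

Assume that we are in this last situation. The second Taylor coefficient solves
$$
\gr\hat z_2+U\hat X_2=f_*+F_Y\cdot\eta_*,\qquad B_0\hat z_2+\dv\hat X_2=g_*,\qquad \hat Y_2=G_0\hat X_2+\eta_*
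$$
on $(0,r_*)$. The first coefficient being bounded, the expansion of $\Psi$ gives
$$
\tfrac12p^2M''(p)=\kappa P_0\hat z_2+O\big(P_0(1+|\hat X_2|)\big).
$$
Thus $|\hat X_2'|\le C(d^{-\alpha-1}+|\hat X_2|)$ near $r_*$, whence $\hat X_2=O(d^{-\alpha})$. It follows that $P_0\hat X_2\to0$ and $P_0\hat z_2\to p^2M''(p)/(2\kappa_*)$ as $r\to r_*$. Green's formula on $(0,r)$ now yields
\begin{equation}\label{betaM}
\beta=\lim_{r\to r_*}r^3\Pi\,(\hat z_2e-z_e\hat X_2)=\frac{r_*^3\,\omega(r_*)\,p^2}{2\kappa_*}\,e(r_*)M''(p).
\end{equation}

The next proposition records what has been proved.

\begin{proposition}\label{spec}
The eigenvalue $\Lambda$ is simple, $e$ and $z_e$ are bounded, and $e(r_*)\ne0$. Problem \eqref{stat} has a bounded solution if $E<\Lambda$. For $E=\Lambda$, it has one if and only if $\langle f,e\rangle_1=\langle g,z_e\rangle_2$.

If $M'(p)<0$, then $\Lambda<0$. If $M'(p)=0$ and $\Lambda\ge0$, then $\Lambda=0$, and $e$ can be normalized so that \eqref{betaM} holds.
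\end{proposition}

Under the hypotheses of Theorem \ref{main}, we are therefore in one of two cases:
$$
\text{Case I: }\ \Lambda<0,\ \ \theta=e^{\lambda t};\qquad\qquad \text{Case II: }\ \Lambda=0,\ \ \beta\ne0,\ \ \theta=t^{-2}.
$$

\section{Einstein--Euler high order approximate solutions}\label{sec3}

Write \eqref{sys} as $\sM(u)u_t+\sJ u=\Phi(u)$, where
$$
\sM=\operatorname{diag}(A,B,1,1),\qquad \sJ u=(\gr z,\dv v,0),\qquad \Phi=(F,0,Gv).
$$
For an approximate solution $u_\app$, the residual is
$$
\mathcal R=\sM(u_\app)\partial_tu_\app+\sJ u_\app-\Phi(u_\app).
$$

\begin{proposition}\label{approx}
Let $b_1=\pm1$ in Case I, and $b_1=6\langle A_0e,e\rangle_1/\beta$ in Case II. For every integer $K\ge1$, there is a function $u_\app$, polynomial in $e^{\lambda t}$ in Case I and in $1/t$ in Case II, whose coefficients and their images under $\sJ$ are bounded, such that in $L^\infty$, as $t\to-\infty$,
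\begin{gather}
v_\app=b_1\dot\theta\,e+O(\theta\dot\theta),\qquad (z,Y)_\app=b_1\theta\,(z_e,G_0e)+O(\theta^2),\label{lead}\\
\partial_t^i\mathcal R=O(\theta^{K+2})\qquad\text{for all }i\ge0 .\label{res}
\end{gather}
\end{proposition}

\begin{proof}
In both cases we look for a formal solution
$$
v=\partial_t\sum_{k\ge1}\theta^kX_k,\qquad (z,Y)=\sum_{k\ge1}\theta^k(z_k,Y_k),
$$
starting from $(X_1,z_1,Y_1)=b_1(e,z_e,G_0e)$. This solves the equations at the lowest order. Once the series is constructed, we truncate it at $k=K+2$. By (S1), the residual is then a smooth $L^\infty$-valued function of $e^{\lambda t}$, or of $1/t$. It vanishes at the origin to the order required by \eqref{res}.

In Case I, the terms of order $\theta^k$ in \eqref{sys} read, thanks to (S3),
$$
k^2\lambda^2A_0X_k+\gr z_k-F_Y\cdot Y_k=f_k,\quad B_0z_k+\dv X_k=g_k,\quad Y_k=G_0X_k+\eta_k .
$$
The sources are polynomials in the previous coefficients, and hence are bounded. After eliminating $Y_k$, this is \eqref{stat} with $E=k^2\Lambda$. For $k\ge2$ we have $E<\Lambda$, and Proposition \ref{spec} applies.

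In Case II, $v$ contains only odd powers of $1/t$, starting with $t^{-3}$. As $A,B,F,G$ are even in $v$, they expand in powers of $t^{-2}$. Let $B_i$ and $G_i$ be the coefficients of $t^{-2i}$ in $B$ and $G$. The terms of order $t^{-2k}$ in the first equation of \eqref{sys}, and of order $t^{-2k-1}$ in the other two, give
\begin{equation}\label{ordk}
\begin{aligned}
\gr z_k-F_Y\cdot Y_k&=f_k-(2k-2)(2k-1)A_0X_{k-1},\\
B_0z_k+\dv X_k&=g_k:=-\sum_{i=1}^{k-1}\frac{k-i}k\,B_iz_{k-i},\\
Y_k-G_0X_k&=\eta_k:=\sum_{i=1}^{k-1}\frac{k-i}k\,G_iX_{k-i}.
\end{aligned}
\end{equation}
Here $f_k$ collects the nonlinear terms of $F-Av_t$. By Proposition \ref{spec}, this system has a bounded solution exactly when
\begin{equation}\label{solv}
\langle f_k+F_Y\cdot\eta_k,e\rangle_1-\langle g_k,z_e\rangle_2=(2k-2)(2k-1)\langle A_0X_{k-1},e\rangle_1 .
\end{equation}
For $k=2$ we have $(f_2,g_2,\eta_2)=b_1^2(f_*,g_*,\eta_*)$. So \eqref{solv} is the equation $\beta b_1^2=6b_1\langle A_0e,e\rangle_1$, which our choice of $b_1$ satisfies.

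Let $k\ge3$, and suppose that \eqref{ordk} has been solved up to order $k-1$. We are free to add $x(e,z_e,G_0e)$ to $(X_{k-1},z_{k-1},Y_{k-1})$, for any $x\in\mathbb R$. In $f_k,g_k,\eta_k$, the coefficient of order $k-1$ occurs only in products with the coefficient of order one. In $g_k$ and $\eta_k$ these are the terms $i=1$ and $i=k-1$, whose weights add up to one. Hence $(f_k,g_k,\eta_k)$ changes by $2b_1x(f_*,g_*,\eta_*)$. The difference between the two sides of \eqref{solv} changes by
$$
x\,\big(12-(2k-2)(2k-1)\big)\langle A_0e,e\rangle_1 .
$$
Since $(2k-2)(2k-1)\ge20$, exactly one value of $x$ makes \eqref{solv} true. This completes the induction.
\end{proof}

\section{Instability analysis in $L^\infty$ norm}\label{sec4}

We now correct $u_\app$ into an exact solution and prove Theorem \ref{main}. We use the spaces $\cX_0,\dots,\cX_{\ell_*}=L^\infty$, the admissible matrices, the class $\mathcal D$, the rate $\nu$ and the norms $[\cdot]$, $[\cdot]'$ of the appendix. Recall that $\nu=1$ in Case I and $\nu=K/|t|$ in Case II.

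\medskip\noindent\emph{Choice of parameters.} Fix an integer $N\ge2\ell_*+1$, large in terms of $j$. Next we choose $\epsilon>0$ small, then $K\ge\max(K_*,2\ell_*+4)$ large, and finally $t_0\le-K$ very negative. Constants denoted by $C$ may depend on the star and on $N$. Those denoted by $C_K$ may also depend on $K$. None depends on $t_0$. For $K$ large and $t\le t_0$, we have
\begin{equation}\label{small}
\|u_\app\|_{L^\infty}\le\epsilon\nu^2,\qquad \|v_\app\|_{L^\infty}+\sum_{i=1}^{N+1}\|\partial_t^iu_\app\|_{L^\infty}\le\epsilon\nu^3 .
\end{equation}
In Case I this is clear. In Case II the left-hand sides are at most $Ct^{-2}=C\nu^2/K^2$ and $C|t|^{-3}=C\nu^3/K^3$, because the leading terms in \eqref{lead} do not depend on $K$. This is where the high order of the approximation pays off. In both cases,
\begin{equation}\label{triv}
\nu\le1,\qquad \nu^{-1}\le\theta^{-1/2},\qquad \int_{-\infty}^t\theta^y\le C\theta^{y-1/2}\quad(y\ge1).
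\end{equation}

The function $u=u_\app+w$ solves \eqref{sys} if and only if
\begin{equation}\label{eqw}
\sM(u_\app+w)w_t+\sJ w-\partial_u\Phi(0)w=-\mathcal R+\mathcal N(w),
\end{equation}
where $\partial_u\Phi(0)w=(F_Y\cdot Y,0,G_0v)$ for $w=(v,z,Y)$, and
\begin{align*}
\mathcal N(w)={}&\Phi(u_\app+w)-\Phi(u_\app)-\partial_u\Phi(0)w\\&-\big(\sM(u_\app+w)-\sM(u_\app)\big)\partial_tu_\app .
\end{align*}
Let $\mathsf Sw$ be the linear part of $\mathcal N(w)$. By (S1), (S2) and \eqref{small}, the matrix $\mathsf S$ and its first $N$ time derivatives are admissible, of size $C\epsilon\nu^2$ and also of size $C_K\theta$. Their blocks mapping $(z,Y)$ to $(z,Y)$ are of size $C\epsilon\nu^3$, since each entry there contains a factor $v_\app$ or a time derivative of $u_\app$. The time derivatives of $\sM(u_\app)$ of orders $1$ to $N$ are diagonal, of size $C\epsilon\nu^3$ and also $C_K\theta$.

Take a smooth function $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. Put $\chi_k(t)=\chi(t+2^k)$. Starting from $w_0=0$, we define $w_{k+1}\in\mathcal D$ by
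\begin{equation}\label{iter}
\sM(u_\app+w_k)\partial_tw_{k+1}+\sJ w_{k+1}-\partial_u\Phi(0)w_{k+1}=-\chi_k\mathcal R+\mathcal N(w_k).
\end{equation}

\medskip\noindent\emph{Uniform bounds.} Let $\theta_\ell=\theta^{K-1/2-2\ell}$. For $w\in\mathcal D$, let $\tn w$ be the largest of the finite quantities
$$
[\partial_t^iw]\quad(i\le N),\qquad\quad \sup_{t\le t_0}\theta_\ell^{-1}\|\partial_t^iw\|_{\cX_\ell}\quad(1\le\ell\le\ell_*,\ i\le N-\ell).
$$
By \eqref{triv} and the choice of $K$,
\begin{equation}\label{lev}
\begin{aligned}
\|\partial_t^iw\|_{\cX_\ell}&\le C\theta_\ell\tn w&&(0\le\ell\le\ell_*,\ i\le N-\ell),\\
\|\partial_t^iw\|_{L^\infty}&\le\theta^3\tn w&&(i\le N-\ell_*).
\end{aligned}
\end{equation}
We claim that $\tn{w_k}\le1$ for all $k$. Assume this for $\tilde w=w_k$. By \eqref{small} and \eqref{lev}, the coefficients $A,B$ evaluated at $u_\app+\tilde w$ satisfy \eqref{hyp}. So Lemma \ref{energy} provides $w=w_{k+1}$.

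For $i\le N$, the derivative $\partial_t^iw$ solves the same linear system, with source
$$
S_i=-\partial_t^i(\chi_k\mathcal R)+\Big\{\partial_t^i(\mathsf S\tilde w)-[\partial_t^i,\sM(u_\app)]w_t\Big\}+\mathcal Q_i .
$$
By the formulas of Taylor and Leibniz, $\mathcal Q_i$ is a sum of terms with bounded coefficients, each containing at least two factors $\partial_t^{i'}\tilde w$ or $\partial_t^{i'}w$. At most one factor involves $w$. Each order $i'$ is at most $i$, and the orders add up to at most $i+1$. All factors but one of highest order therefore have order at most $(N+1)/2\le N-\ell_*$, and we bound them in $L^\infty$. By (S2), the remaining factor is multiplied by an admissible matrix. Writing $Z=1+\tn w$, we obtain
\begin{equation}\label{Si}
\|\mathcal Q_i\|_{\cX_\ell}\le C_K\theta^3\theta_\ell Z,\qquad \|S_i\|_{\cX_\ell}\le C_K\theta\,\theta_\ell Z\qquad(i\le N-\ell).
\end{equation}

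The bounds on $\mathsf S$ and $\sM(u_\app)$ show that the term in braces has $[\cdot]'$ norm at most $C\epsilon Z$. By \eqref{res}, \eqref{triv} and \eqref{Si}, the two other terms have $[\cdot]'$ norm at most $C_K\theta(t_0)Z$. Lemma \ref{energy} gives
\begin{equation}\label{top}
[\partial_t^iw]\le C_*\big(C\epsilon+C_K\theta(t_0)\big)Z\qquad(i\le N).
\end{equation}

Now let $\ell<\ell_*$ and $i\le N-\ell-1$. The equation for $\partial_t^iw$, with \eqref{lev} and \eqref{Si}, yields $\|\sJ\partial_t^iw\|_{\cX_\ell}\le C_K\theta_\ell Z$. By \eqref{gain}, the components $v,z$ of $\partial_t^iw$ are bounded in $\cX_{\ell+1}$ by $C_K\theta^2\theta_{\ell+1}Z$. The component $Y$ is the time integral of $G_0\partial_t^iv$ plus the last component of $S_i$. This integrand is bounded in $\cX_{\ell+1}$ by $C_K\theta\,\theta_{\ell+1}Z$. Using \eqref{triv}, we conclude that
\begin{equation}\label{low}
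\|\partial_t^iw\|_{\cX_{\ell+1}}\le C_K\theta(t_0)^{1/2}\,\theta_{\ell+1}Z .
\end{equation}
With $\epsilon$ small and $t_0$ very negative, \eqref{top} and \eqref{low} give $\tn w\le\frac12(1+\tn w)$. The claim follows.

\medskip\noindent\emph{Convergence.} The difference $w_{k+1}-w_k$ solves the linear system in \eqref{iter}, with source
\begin{multline*}
-(\chi_k-\chi_{k-1})\mathcal R+\mathcal N(w_k)-\mathcal N(w_{k-1})\\-\big(\sM(u_\app+w_k)-\sM(u_\app+w_{k-1})\big)\partial_tw_k .
\end{multline*}
Apart from the first term, this equals $(\mathsf S+\mathsf S_k)(w_k-w_{k-1})$, where $\mathsf S_k$ is admissible of size $C_K\theta^3$. The first term is supported in $t\le-2^{k-1}$. So Lemma \ref{energy} gives
$$
[w_{k+1}-w_k]\le\tfrac12[w_k-w_{k-1}]+C_K\theta(-2^{k-1}).
$$
The last terms are summable, and $w_k$ converges to some $w$ for the norm $[\cdot]$. By interpolation, the convergence holds locally in $C^{N-1}((-\infty,t_0];\cX_0)$. Since $\sJ$ is closed, $w$ solves \eqref{eqw}. It inherits the bounds
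\begin{equation}\label{wfinal}
\|\partial_t^iw(t)\|_{L^\infty}\le\theta^3\qquad(i\le N-\ell_*).
\end{equation}

\medskip\noindent\emph{Return to the Einstein--Euler system.} The function $u=u_\app+w$ solves \eqref{sys}, so $Q$ and $P$ are Lipschitz in $r$. The identities \eqref{prop} thus hold in the sense of distributions. As $t\to-\infty$, $u\to0$ uniformly, so that $\mathcal C_1$ and $\mathcal C_2$ tend to zero as distributions in $r$. They therefore vanish identically, and \eqref{EE} holds.

To see that the solution is regular inside the star, extend $u$ evenly to $|r|<r_*$. The functions $A,B,F,G$ are smooth and even in $r$ there. Suppose that $u$ is in $W^{k,\infty}_{\rm loc}$ with respect to $r$, together with a certain number of time derivatives. The first equation of \eqref{sys} gives $z\in W^{k+1,\infty}_{\rm loc}$. The second equation and \eqref{con} give $r\partial_r(v,Y)\in W^{k,\infty}_{\rm loc}$. The formula for $\Gamma^2$, which carries a factor $r^2$, then gives $\Gamma\in W^{k+1,\infty}_{\rm loc}$. By \eqref{rep} and \eqref{con}, each of $v$, $(1+\xi)^3$ and $\mu+\zeta$ has the form $\int_0^1y^2\phi(yr)\,dy$, where $\phi$ is a smooth function of $(r,z,z_t,\Gamma)$. Hence $u\in W^{k+1,\infty}_{\rm loc}$, at the cost of two time derivatives.

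For $N$ large, $u$ is thus as regular as we wish in $(t,x)$. So is the spatial metric
$$
(R/r)^2dx^2+\big((R'/\Gamma)^2-(R/r)^2\big)dr^2,
$$
whose second coefficient is even in $r$ and vanishes at $r=0$. These bounds are uniform in $t$. By interpolation, $u(t)$ also tends to zero in $C^j$ on compact subsets of the ball.

At the surface, \eqref{sys} and \eqref{con} show that $R,V,V_t,m,h$ are Lipschitz and that $R'$ is bounded above and below. Since $m_t=O(P_0)$, we have $m(t,r_*)=M$. The second fundamental form of the surface is determined by its proper acceleration $-\Gamma h'/R'$ and by $\Gamma/R$. At $r=r_*$, the equations \eqref{EE} give
$$
\Gamma^2=1+V^2-\frac{2M}R,\qquad -\frac{\Gamma h'}{R'}=\frac{V_t+M/R^2}\Gamma .
$$
These are the values for the radial timelike curve $R(t,r_*)$, with proper time $t$, in the Schwarzschild spacetime of mass $M$. The junction conditions follow, and the solution is of class $C^j$.

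\medskip\noindent\emph{Conclusion.} Since $h_0(r_*)=1$, the estimates \eqref{lead} and \eqref{wfinal} give \eqref{asy} with $b=r_*b_1e(r_*)\ne0$. In Case I, $b_1$ may have either sign. In Case II, \eqref{betaM} shows that $b$ has the sign of $M''(p)$.

Decrease $t_0$ so that the factors $1+O(\theta)$ in \eqref{asy} are at least $1/2$, and set $\delta=\frac12|b|\min(\theta(t_0),\dot\theta(t_0))$. Let $C'$ be such that $\|u(t)\|_{(j)}\le C'\theta(t)$ for $t\le t_0$. Given a small $\varepsilon$, define $t_\varepsilon<t_0$ by $C'\theta(t_\varepsilon)=\varepsilon$. The translate $u(t_\varepsilon+\cdot)$ has the required properties, with $T_\varepsilon=t_0-t_\varepsilon$. This proves Theorem \ref{main}. \qed

\appendix

\section{Linear estimates}

For $w=(v,z,Y)$ we use the Hilbert space $\cX_0=H_1\times H_2\times H_1^2$, and $\|\cdot\|$ denotes the norm of a component in its own factor. For $\ell\ge1$, put
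\begin{gather*}
\sigma_\ell=\big(\tfrac52-\ell\big)_+,\qquad \tau_\ell=\tfrac14(2\alpha+3-\ell)_+,\\
\|w\|_{\cX_\ell}=\|r^{\sigma_\ell}d^{\tau_{\ell+1}}(v,Y)\|_{L^\infty}+\|r^{\sigma_{\ell+1}}d^{\tau_\ell}z\|_{L^\infty}.
\end{gather*}
All these spaces contain $L^\infty$, and $\cX_{\ell_*}=L^\infty$ for $\ell_*=\lceil2\alpha+3\rceil$.

A matrix-valued function of $r$ is \emph{admissible of size $s$} if its entries are bounded by $s$, those mapping $z$ to $(v,Y)$ by $sd$, and those mapping $(v,Y)$ to $z$ by $sr$. A comparison of the weights, using \eqref{vac}, shows that such a matrix has norm at most $Cs$ on every $\cX_\ell$, $\ell\ge0$.

\begin{lemma}[Gain of weights]\label{weights}
For $v$ and $z$ in the maximal domains of $\dv$ and $\gr$,
\begin{equation}\label{rep}
v(r)=\frac1{r^3}\int_0^ry^2\dv v\,dy,\qquad z(r)=-\frac1{\Pi(r)}\int_r^{r_*}y\,n_0\gr z\,dy .
\end{equation}
One has $\gr=-\dv^*$, and the domain of $\dv$ embeds compactly in $H_1$. For every $\ell\ge0$,
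\begin{equation}\label{gain}
\|(v,z,0)\|_{\cX_{\ell+1}}\le C\|(\gr z,\dv v,0)\|_{\cX_\ell}.
\end{equation}
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, the integrals in \eqref{rep} converge, and they are bounded as follows:
\begin{equation}\label{CS}
Cr^{-3/2}d^{-\alpha/2}\|\dv v\|\quad\text{and}\quad Cr^{-1/2}d^{-(\alpha+1)/2}\|\gr z\|
\end{equation}
bound the two right-hand sides. These weights belong to $H_1$ and $H_2$ respectively. The left-hand sides can differ from the right-hand sides only by multiples of $r^{-3}\notin H_1$ and $1/\Pi\notin H_2$. This proves \eqref{rep}, and also \eqref{gain} for $\ell=0$.

By \eqref{CS}, $r^3\Pi vz$ tends to zero at both ends of the interval. Hence $\langle\gr z,v\rangle_1=-\langle z,\dv v\rangle_2$. The domains being maximal, $\gr=-\dv^*$. A bounded set in the domain of $\dv$ is bounded in $H^1_{\rm loc}$ and is dominated by a fixed element of $H_1$, so it is relatively compact in $H_1$.

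Finally, for $0\le\sigma\le3/2$ and $0\le\tau\le(\alpha+1)/2$, we have
$$
\frac1{r^3}\int_0^ry^{2-\sigma}d^{-\tau}dy\le Cr^{-\sigma}d^{-(\tau-1/2)_+},\qquad \frac1\Pi\int_r^{r_*}y^{1-\sigma}n_0d^{-\tau}dy\le Cd^{-\tau}.
$$
Since $(\tau_\ell-\frac12)_+=\tau_{\ell+2}$, this gives \eqref{gain} for $\ell\ge1$.
\end{proof}

Let $\mathcal D$ be the class of functions in $C^\infty((-\infty,t_0];L^\infty)$ that vanish for $t$ near $-\infty$. We study the linear system
\begin{equation}\label{lin}
\bar Av_t+\gr z-F_Y\cdot Y=f,\qquad \bar Bz_t+\dv v=g,\qquad Y_t-G_0v=\eta .
\end{equation}
Put $\nu=1$ in Case I and $\nu=K/|t|$ in Case II. For $w=(v,z,Y)$ and $S=(f,g,\eta)$, define
\begin{align*}
[w]&=\sup_{t\le t_0}\theta^{-K}\big(\|v\|+\nu\|z\|+\nu\|Y\|\big),\\
[S]'&=\sup_{t\le t_0}\theta^{-K}\big(\nu^{-1}\|f\|+\nu^{-2}\|g\|+\nu^{-2}\|\eta\|\big).
\end{align*}

\begin{lemma}[Energy bounds]\label{energy}
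There are $\epsilon_*,K_*,C_*>0$, depending only on the star, with the following property. Let $K\ge K_*$ and $t_0\le-K$. Let $\bar A,\bar B\in C^\infty((-\infty,t_0];L^\infty)$ satisfy
\begin{equation}\label{hyp}
|\bar A-A_0|+|\bar B-B_0|\le\epsilon_*\nu^2,\qquad |\bar A_t|+|\bar B_t|\le\epsilon_*\nu^3 .
\end{equation}
For every $S\in\mathcal D$, the system \eqref{lin} has a unique solution $w\in\mathcal D$. It satisfies $\sJ w\in\mathcal D$ and $[w]\le C_*[S]'$.
\end{lemma}

\begin{proof}
By Lemma \ref{weights}, $\sJ$ is skew-adjoint on $\cX_0$. Project \eqref{lin} on the spectral subspace of $\sJ$ associated with $i[-k,k]$. As $\bar A$ and $\bar B$ are bounded below, this gives a linear ordinary differential equation in a Hilbert space. We solve it with zero data at a time before which $S$ vanishes. Differentiate it $i$ times and take the scalar product with $\partial_t^iw$. The term in $\sJ$ drops out, and Gronwall's lemma bounds every $\partial_t^iw$ on compact time intervals, uniformly in $k$. A weak limit as $k\to\infty$ solves \eqref{lin}, with $w$ and $\sJ w$ smooth in time with values in $\cX_0$.

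If $w$ is smooth with values in $\cX_\ell$, then so is $\sJ w$, by \eqref{lin}. By \eqref{gain}, $(v,z)$ is then smooth with values in $\cX_{\ell+1}$, and so is $Y$ by integration in time. After $\ell_*$ steps we get $w,\sJ w\in\mathcal D$. It remains to prove the estimate, which also gives uniqueness. In what follows, $C$ depends only on the star.

In Case I, the time derivative of $\langle\bar Av,v\rangle_1+\langle\bar Bz,z\rangle_2+\|Y\|^2$ is at most $C\|w\|_{\cX_0}(\|w\|_{\cX_0}+\|S\|_{\cX_0})$. Integration gives $[w]^2\le CK^{-1}[w]([w]+[S]')$, and we conclude by taking $K_*$ large.

In Case II, set
$$
x=\sup_{t\le t_0}\theta^{-K}\|v\|,\qquad y=\sup_{t\le t_0}\theta^{-K}\nu\|z\|,\qquad s=[S]' .
$$
For $i\ge0$ we have $\int_{-\infty}^t\theta^K\nu^i\le\theta^K\nu^{i-1}$, and the same with $\theta^{2K}$ in place of $\theta^K$. Let $X=\int_{-\infty}^tv$ and $\tilde\eta=\int_{-\infty}^t\eta$, so that $Y=G_0X+\tilde\eta$. Then
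\begin{equation}\label{XY}
\|X\|\le x\nu^{-1}\theta^K,\qquad \|\tilde\eta\|\le s\nu\theta^K,\qquad \nu\|Y\|\le C(x+s)\theta^K .
\end{equation}
Integrating the second equation of \eqref{lin}, we find
\begin{gather*}
\tilde g:=B_0z+\dv X=(B_0-\bar B)z+\int_{-\infty}^t(g+\bar B_tz),\\
\|\tilde g\|\le C(s+\epsilon_*y)\nu\theta^K .
\end{gather*}
The first equation reads $\bar Av_t+\gr z+UX=f+F_Y\cdot\tilde\eta$. Hence the energy
$$
\mathcal E=\langle\bar Av,v\rangle_1+\langle\bar Bz,z\rangle_2+\langle UX,X\rangle_1
$$
satisfies
$$
\dot{\mathcal E}=\langle\bar A_tv,v\rangle_1+\langle\bar B_tz,z\rangle_2+2\langle f+F_Y\cdot\tilde\eta,v\rangle_1+2\langle g,z\rangle_2\le C\Delta\,\nu\theta^{2K},
$$
where $\Delta=\epsilon_*(x^2+y^2)+s(x+y)+s^2$. Therefore $\mathcal E\le C\Delta\theta^{2K}$. On the other hand,
$$
\mathcal E=\langle\bar Av,v\rangle_1+q(X)+\langle(\bar B-B_0)z,z\rangle_2+2\langle z,\tilde g\rangle_2-\langle B_0^{-1}\tilde g,\tilde g\rangle_2 .
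$$
The last three terms are $O(\Delta\theta^{2K})$, and $q(X)\ge0$ because $\Lambda=0$. It follows that $x^2\le C\Delta$. The definition of $\mathcal E$ also gives $\|z\|^2\le C(\Delta\theta^{2K}+\|X\|^2)$. By \eqref{XY} and $\nu\le1$, we get $y^2\le C(\Delta+x^2)$. Thus $x^2+y^2\le C\Delta$, and for small $\epsilon_*$ this implies $x+y\le Cs$. With \eqref{XY}, the lemma follows.
\end{proof}

\end{document}
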